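# Stable conjugacy in the plane Cremona group: fixed curves and odd isogenies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the birational involutions of the complex plane up to stable conjugacy, which settles a problem recorded as open by Prokhorov. A fixed curve of genus at least 2 is a complete stable invariant. For a fixed elliptic curve, the complete stable invariant is its class under isogenies of odd degree. In particular, infinitely many non-conjugate involutions of $\mathrm{Cr}_2$ become conjugate in $\mathrm{Cr}_6$. We also prove that stable conjugacy implies conjugacy for all cyclic subgroups of order at least 7. Apart from one configuration, the same holds for every finite subgroup in which a non-trivial element fixes a curve of genus at least 2.

## 1. Introduction

We work over $\mathbb C$. Let $\mathrm{Cr}_n=\mathrm{Bir}(\mathbb P^n)$, and embed $\mathrm{Cr}_2$ in $\mathrm{Cr}_n$ by acting trivially on the additional variables. Two subgroups or elements of $\mathrm{Cr}_2$ are *stably conjugate* if they are conjugate in some $\mathrm{Cr}_n$.

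A map *fixes* a curve if it restricts to the identity on it. An element $\sigma\in \mathrm{Cr}_2$ of prime order fixes at most one curve of positive genus [BB, dF]. We write $\Gamma_\sigma$ for the smooth projective model of this curve and $\gamma(\sigma)$ for its genus. If there is no such curve, we put $\gamma(\sigma)=0$.

### Previous results

Ordinary conjugacy of cyclic subgroups is governed by fixed curves. Bayle and Beauville [BB] proved that $\Gamma_\sigma$ (or its absence) determines an involution up to conjugacy. Blanc [Bl] proved that a finite cyclic subgroup is determined by the curves of positive genus fixed by its non-trivial elements, together with its action on them. For non-cyclic groups see [DI, CTZ].

Much less was known about stable conjugacy.

* Bogomolov and Prokhorov [BP] proved that $H^1(\langle\sigma\rangle,\operatorname{Pic}X)\cong(\mathbb Z/p)^{2\gamma(\sigma)}$ when $\sigma$ has prime order $p$ and acts on a smooth projective rational surface $X$. Hence the *genus* is a stable invariant. Shinder [Sh] and Kresch–Tschinkel [KT1] extended this computation to other groups.
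* An invariant due to Cavenaghi–Katzarkov–Kontsevich and Kresch–Tanimoto–Tschinkel detects fixed curves of genus at least 2 on rational threefolds; see [KT2, §4]. It uses the intermediate Jacobian and is specific to $\mathrm{Cr}_3$.
* Some non-cyclic groups are stably conjugate without being conjugate, for example two copies of $S_3\times\mathbb Z/2$ [Is, LPR]. The related problem of stable linearizability is studied in [P1, TZ].

The classification remained open even for groups of order 2. Prokhorov [P2, §6] points out that $H^1$ is a discrete invariant, and that stable conjugacy is not known for involutions whose fixed curves are non-isomorphic but have the same genus.

### New results

**Theorem A.** *Two involutions $\sigma,\sigma'\in\mathrm{Cr}_2$ are stably conjugate if and only if one of the following holds.*

1. *$\gamma(\sigma)=\gamma(\sigma')=0$.*
2. *$\gamma(\sigma)=\gamma(\sigma')=1$, and there is an isogeny $\Gamma_\sigma\to\Gamma_{\sigma'}$ of odd degree.*
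3. *$\gamma(\sigma)=\gamma(\sigma')\ge2$, and $\Gamma_\sigma\cong\Gamma_{\sigma'}$.*

*In cases 1 and 3 they are conjugate in $\mathrm{Cr}_2$. In case 2 they are conjugate in $\mathrm{Cr}_6$.*

For $\operatorname{Im}\tau>0$, the curves $\mathbb C/(\mathbb Z+n\tau\mathbb Z)$ with $n$ odd and positive are related by isogenies of odd degree, and their $j$-invariants tend to infinity. So every stable class in case 2 contains infinitely many conjugacy classes. To our knowledge, these are the first cyclic subgroups of $\mathrm{Cr}_2$ shown to be stably conjugate but not conjugate.

The rigidity in case 3 extends to arbitrary finite groups. Call a finite subgroup of $\mathrm{Cr}_2$ *exceptional* if its non-trivial elements fixing curves of positive genus are exactly three commuting involutions, with curves of genera $2,1,1$.

**Theorem B.** *Let $G\subset\mathrm{Cr}_2$ be a finite non-exceptional subgroup in which some non-trivial element fixes a curve of genus at least 2. Then every subgroup of $\mathrm{Cr}_2$ that is stably conjugate to $G$ is conjugate to $G$ in $\mathrm{Cr}_2$.*

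**Theorem C.** *Two finite cyclic subgroups of $\mathrm{Cr}_2$ of order at least 7 are stably conjugate if and only if they are conjugate.*

We do not settle the exceptional case, or the cyclic groups of orders 3 to 6 whose fixed curves of positive genus are all elliptic. For these groups, Theorem 2.2 determines each fixed elliptic curve up to isogeny. We also do not know whether the dimension 6 in Theorem A is optimal.

### Method

We use the two ideas of [Bl]. The fixed curves *with their group action* form the invariant. Hilbert's Theorem 90 and Tsen's theorem then reconstruct a de Jonquières group from this invariant.

Section 2 shows how much of the invariant survives stabilization. It combines the "going down" of fixed points [RY, Appendix] with the cohomology group of [BP]. Section 3 constructs the conjugation in $\mathrm{Cr}_6$; it is modelled on the rationality of torsors over Châtelet surfaces [CSS] (compare [TZ]). Section 4 extends Blanc's reconstruction to all finite groups. Sections 5 and 6 prove Theorems B and C.

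### Conventions

A *$G$-surface* is a smooth projective rational surface with a faithful action of a finite group $G$. Every finite subgroup of $\mathrm{Cr}_2$ comes from a $G$-surface that is either a del Pezzo surface or has a $G$-invariant conic bundle structure [DI].

Two $G$-surfaces $X,Y$ are *stably equivalent* if $X\times\mathbb P^n$ and $Y\times\mathbb P^n$ are $G$-birational for some $n$, with trivial action on $\mathbb P^n$. Two finite subgroups are stably conjugate exactly when they give stably equivalent $G$-surfaces under some identification of the groups. Objects attached to $Y$ carry a prime.

## 2. The fixed curve as a stable invariant

Let $X$ be a $G$-surface and $H\subset G$ a subgroup. Let $\sigma\in H$ have prime order $p$, with $\gamma(\sigma)>0$. Since $\sigma$ acts trivially on $\Gamma_\sigma\subset X$, restriction of cocycles defines a homomorphism
$$r_\sigma\colon H^1(H,\operatorname{Pic}X)\to H^1(\langle\sigma\rangle,\operatorname{Pic}\Gamma_\sigma)=\operatorname{Pic}(\Gamma_\sigma)[p],\qquad [c]\mapsto c(\sigma)|_{\Gamma_\sigma}.$$

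We need the following precise form of the theorem of Bogomolov and Prokhorov; compare [Sh, KT1].

**Lemma 2.1.** *For $H=\langle\sigma\rangle$, the map $r_\sigma$ is bijective.*

*Proof.* Both groups have order $p^{2\gamma(\sigma)}$ by [BP, Theorem 1.1], so it suffices to prove injectivity.

Let $c$ be a cocycle with $r_\sigma[c]=0$. Represent $c(\sigma)$ by a divisor $D$ whose support avoids a chosen point on each component of $X^\sigma$. The cocycle condition gives
$$D+\sigma D+\dots+\sigma^{p-1}D=\operatorname{div}h$$
for some rational function $h$, which is a unit at the chosen points. The function $\sigma h/h$ is constant, and evaluation at one of these points shows that it is $1$. So $h$ lies in $k=\mathbb C(X)^\sigma$.

On every fixed curve $C$ we have $\operatorname{div}(h|_C)=p\,D|_C$. The divisor $D|_C$ is principal: by assumption if $C=\Gamma_\sigma$, and because it has degree $0$ if $C$ is rational. Hence $h|_C$ is a $p$-th power.

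Let $S$ be the minimal resolution of $X/\langle\sigma\rangle$. We check that the cyclic algebra $A=(\mathbb C(X)/k,\sigma,h)$ is unramified along every prime divisor $B\subset S$.

* Suppose $B$ is the image of a fixed curve, or lies over an isolated fixed point. Then $h$ is a unit along $B$ and $h|_B$ is a $p$-th power (a constant, in the second case). By Hensel's lemma, $A$ splits over the completion.
* Otherwise $\mathbb C(X)/k$ is unramified at $B$. If $B$ splits, then $A$ splits over the completion. If $B$ is inert, the curve above it is $\sigma$-invariant, so its multiplicity in $\sum\sigma^iD$ is divisible by $p$. Then $p$ divides $v_B(h)$, and the residue of $A$ vanishes.

The surface $S$ is unirational, hence rational, so its Brauer group is zero. Therefore $A$ splits, and $h$ is the norm of some $h_1\in\mathbb C(X)^*$.

The divisor $D-\operatorname{div}h_1$ has norm zero in the permutation module $\operatorname{Div}X$. It is therefore of the form $(\sigma-1)D_1$, and $[c]=0$. ∎

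**Theorem 2.2.** *Let $X,Y$ be stably equivalent $G$-surfaces. Then $\gamma(\sigma)=\gamma'(\sigma)$ for every $\sigma\in G$ of prime order. Moreover, there are isomorphisms*
$$\theta_H\colon H^1(H,\operatorname{Pic}Y)\to H^1(H,\operatorname{Pic}X)\qquad(H\subset G)$$
*and, for each $\sigma$ of prime order $p$ with $\gamma(\sigma)>0$, a non-constant morphism $\varphi_\sigma\colon\Gamma_\sigma\to\Gamma'_\sigma$, with the following properties.*

1. *$\varphi_{g\sigma g^{-1}}\circ g=g\circ\varphi_\sigma$ for all $g\in G$.*
2. *$r_\sigma\circ\theta_H=\varphi_\sigma^*\circ r'_\sigma$ whenever $\sigma\in H$.*
3. *If $\gamma(\sigma)\ge2$, then $\varphi_\sigma$ is an isomorphism. If $\gamma(\sigma)=1$, it is an isogeny of degree prime to $p$, for suitable origins.*

*Proof.* Choose a smooth projective $G$-variety $Z$ with equivariant birational morphisms $\mu\colon Z\to X\times\mathbb P^n$ and $Z\to Y\times\mathbb P^n$. Let $a\colon Z\to X$ and $b\colon Z\to Y$ be the induced maps.

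The module $\operatorname{Pic}Z$ is the direct sum of $a^*\operatorname{Pic}X$ and a permutation module, spanned by the hyperplane class and the $\mu$-exceptional divisors. So $a^*$ induces an isomorphism on $H^1(H,\operatorname{Pic})$, and so does $b^*$. Put $\theta_H=(a^*)^{-1}b^*$.

The map $\mu$ is an isomorphism over an invariant open set $U$ whose complement has codimension at least 2. Each $\Gamma_\sigma\times\mathbb P^n$ is a divisor, so it meets $U$. We can thus choose one point $z\in\mathbb P^n$ such that every $\Gamma_\sigma\times\{z\}$ meets $U$. By properness, the restriction of $\mu^{-1}$ to $\Gamma_\sigma\times\{z\}$ extends to a morphism $s_\sigma\colon\Gamma_\sigma\to Z$.

Put $\varphi_\sigma=b\circ s_\sigma\colon\Gamma_\sigma\to Y$. Property 1 holds because $\mu$ and $b$ are equivariant and $z$ is fixed. In particular, $\varphi_\sigma$ maps into a component $F$ of $Y^\sigma$. Since $a\circ s_\sigma$ is the inclusion of $\Gamma_\sigma$ in $X$, we have
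$$r_\sigma\theta_H[c]=\varphi_\sigma^*\big(c(\sigma)|_F\big).\tag{2.1}$$

For $H=\langle\sigma\rangle$, Lemma 2.1 shows that the left side defines a bijection onto the non-zero group $\operatorname{Pic}(\Gamma_\sigma)[p]$. Hence $\varphi_\sigma$ is non-constant and $\operatorname{Pic}(F)[p]\neq0$. So $F=\Gamma'_\sigma$, and (2.1) is property 2.

Applying Lemma 2.1 to $Y$, we find that
$$\varphi_\sigma^*\colon\operatorname{Pic}(\Gamma'_\sigma)[p]\to\operatorname{Pic}(\Gamma_\sigma)[p]$$
is bijective. The two genera are therefore equal. By symmetry, they are also equal when $\gamma(\sigma)=0$.

In genus at least 2, the Riemann–Hurwitz formula shows that $\varphi_\sigma$ is an isomorphism. In genus 1, the dual isogeny $\varphi_\sigma^*$ is injective on $p$-torsion, so its degree is prime to $p$. ∎

## 3. Odd isogenies give stable conjugacies

For a square-free polynomial $f$, let $\sigma_f$ be the involution $(x,u)\mapsto(x,f(x)/u)$. It fixes the curve $u^2=f(x)$. Let $D_n(f)$ be the group of order $2n$ generated by $\sigma_f$ and $(x,u)\mapsto(x,\zeta u)$, where $\zeta$ is a primitive $n$-th root of unity.

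**Proposition 3.1.** *Let $f,\tilde f$ be monic square-free cubics. Suppose that the elliptic curves $E\colon y^2=f(x)$ and $\tilde E\colon \tilde y^2=\tilde f(\tilde x)$ are related by an isogeny of odd degree. Then $D_n(f)$ and $D_n(\tilde f)$ are conjugate in $\mathrm{Cr}_6$ for every $n\geq1$.*

*Proof.* **Step 1: the isogeny.** Let $\phi\colon E\to\tilde E$ have odd degree. It is bijective on 2-torsion. Write $f=\prod(x-e_i)$ and $\tilde f=\prod(\tilde x-\tilde e_i)$, numbered so that $\phi$ maps $T_i=(e_i,0)$ to $(\tilde e_i,0)$.

The function $\tilde x\circ\phi$ is even, so it equals $R(x)$ for some $R\in\mathbb C(x)$. The divisor of $R(x)-\tilde e_i$ on $E$ is
$$2\sum_{\kappa\in\ker\phi}\big([T_i+\kappa]-[\kappa]\big).$$
The non-zero elements of $\ker\phi$ come in pairs $\pm\kappa$. Comparing divisors gives
$$R(x)-\tilde e_i=(x-e_i)\,r_i(x)^2,\qquad r_i=\text{const}\cdot\prod_{\pm\kappa\ne0}\frac{x-x(T_i+\kappa)}{x-x(\kappa)}.\tag{3.1}$$

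The dual isogeny also has odd degree. It maps $(\tilde e_i,0)$ to $T_i$, because multiplication by an odd integer is the identity on $E[2]$. So identities of the form (3.1) also hold with the two curves exchanged, for the same numbering.

**Step 2: a common field.** Let $M=\mathbb C(x,\tilde x,u,p_1,p_2,p_3)$ be the field of rational functions in six variables. Put
$$v=\frac{f(x)}u,\qquad q_i=\frac{\tilde x-\tilde e_i}{(x-e_i)\,p_i},\qquad \tilde u=u\,p_1p_2p_3 .$$
Let $\sigma$ be the involution of $M$ that fixes $x,\tilde x$ and exchanges $u\leftrightarrow v$ and $p_i\leftrightarrow q_i$. Let $\rho$ multiply $u$ by $\zeta$ and fix the other five variables. These generate a group $D$ of order $2n$.

We have $\sigma(\tilde u)=\tilde f(\tilde x)/\tilde u$ and $\rho(\tilde u)=\zeta\tilde u$. Thus $D$ acts as $D_n(f)$ on $\mathbb C(x,u)$ and as $D_n(\tilde f)$ on $\mathbb C(\tilde x,\tilde u)$.

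The construction is symmetric in these two subfields, on replacing $p_i,q_i$ by their inverses. It therefore suffices to show that $M$ is generated over $\mathbb C(x,u)$ by four $D$-invariant elements. They are then automatically algebraically independent over $\mathbb C(x,u)$.

**Step 3: four invariant generators.** Put
$$c_i=R(x)-\tilde e_i,\qquad P_i=p_i/r_i(x),\qquad Q_i=q_i/r_i(x).$$
By (3.1) we have $\tilde x-\tilde e_i=c_iP_iQ_i$, that is,
$$\tilde x-R(x)=c_i(P_iQ_i-1)\qquad(i=1,2,3).\tag{3.2}$$
We project from the solution $P_i=Q_i=1$. Set
$$s=P_3-1,\quad t=Q_3-1,\quad a_i=\frac{P_i-1}s,\quad b_i=\frac{Q_i-1}t,\quad \lambda=\frac{\tilde x-R(x)}{st},$$
so that $a_3=b_3=1$. Dividing (3.2) by $c_ist$ gives
$$a_i\cdot\frac1t+b_i\cdot\frac1s-\frac1{c_i}\cdot\lambda=-a_ib_i\qquad(i=1,2,3).\tag{3.3}$$

This is a linear system for $1/t,\ 1/s,\ \lambda$ over the field $M_0=\mathbb C(x,a_1,a_2,b_1,b_2)$. Up to the factor $-1/(st)$, its determinant is that of the matrix with rows $(P_i-1,\ Q_i-1,\ 1/c_i)$.

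Since $Q_i=(\tilde x-\tilde e_i)/(c_iP_i)$, the latter determinant is a Laurent polynomial in the independent variables $P_1,P_2,P_3$ over $\mathbb C(x,\tilde x)$. The coefficient of $P_1P_2^{-1}$ is $(\tilde x-\tilde e_2)/(c_2c_3)$, so the determinant is non-zero.

Hence $s,t,\lambda\in M_0$. It follows that $\tilde x=R(x)+\lambda st$ and $p_i=r_i(x)(1+sa_i)$ lie in $M_0$. So
$$M=\mathbb C(x,u)(a_1,a_2,b_1,b_2).$$

The automorphism $\rho$ fixes $a_i$ and $b_i$, and $\sigma$ exchanges them. The four elements
$$a_i+b_i,\qquad (u^n-v^n)(a_i-b_i)\qquad(i=1,2)$$
are therefore $D$-invariant, and they generate $M$ over $\mathbb C(x,u)$. ∎

**Proof of Theorem A.** The conditions are necessary by Theorem 2.2. In cases 1 and 3 the involutions are conjugate in $\mathrm{Cr}_2$ by [BB, Proposition 2.7].

In case 2, the same result shows that they are conjugate to $\sigma_f$ and $\sigma_{\tilde f}$, where $f,\tilde f$ are Weierstrass cubics of their fixed curves. Apply Proposition 3.1 with $n=1$. ∎

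By Theorem 2.2, the converse of Proposition 3.1 also holds for every $n$. The groups $D_n(f)$ show that "genus at least 2" cannot be replaced by "positive genus" in Theorem B, even for groups of large order.

Theorem A also gives stable birational classifications over $\mathbb C(t)$.

**Corollary 3.2.**

1. *For square-free $f\in\mathbb C[x]$ of degree at least 3, let $S_f$ be the surface $U^2-tV^2=f(x)$ over $\mathbb C(t)$. Then $S_f$ and $S_{\tilde f}$ are stably birational over $\mathbb C(t)$ if and only if the curves $y^2=f(x)$ and $y^2=\tilde f(x)$ are birational, or are elliptic and related by an isogeny of odd degree.*
2. *For smooth complex plane quartics $q,\tilde q$, the del Pezzo surfaces $tw^2=q$ and $tw^2=\tilde q$ are stably birational over $\mathbb C(t)$ if and only if the quartics are isomorphic.*

*Proof.* Let $\sigma$ be an involution of a rational surface $X$. Extend it to $\mathbb C(X)(s)$ by $\sigma(s)=-s$, and put $t=s^2$. The surfaces in the statement have function fields $\mathbb C(X)(s)^\sigma$, where $\sigma$ is $\sigma_f$ or the Geiser involution of $w^2=q$.

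A stable equivalence of $X$ and $Y$ induces a stable isomorphism of these fields over $\mathbb C(t)$. Conversely, given such a stable isomorphism, adjoin $s$. This gives an equivariant isomorphism
$$\mathbb C(X)(s,t_1,\dots,t_m)\cong\mathbb C(Y)(s,t_1,\dots,t_m),$$
where the $t_j$ are invariant. On each side, replace the generator $s$ by its product with a non-zero anti-invariant function on the surface. The new generator is invariant, so $X$ and $Y$ are stably equivalent. Now apply Theorem A. ∎

## 4. Reconstructing a de Jonquières group from its fixed curves

Let $K=\mathbb C(x)$, and let $J=\mathrm{PGL}_2(K)\rtimes\mathrm{PGL}_2(\mathbb C)\subset\mathrm{Cr}_2$ be the de Jonquières group.

For $h\in\mathrm{PGL}_2(K)$, let $\Delta(h)\subset\mathbb P^1$ be the set of points where $\det h$ has odd valuation. This set has even cardinality and determines $\det h\in K^*/K^{*2}$. We have $\Delta(hh')=\Delta(h)\mathbin\triangle\Delta(h')$, where $\triangle$ denotes symmetric difference.

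We use three elementary facts; compare [Bl, §3] and [Be].

* **(F1)** An element of finite order at least 3 is conjugate in $\mathrm{PGL}_2(K)$ to $y\mapsto\zeta y$ with $\zeta\in\mathbb C^*$. It has $\Delta=\emptyset$ and fixes only rational curves.
* **(F2)** An involution $\sigma$ is conjugate to $y\mapsto f/y$, for any $f$ in the square class of $\det\sigma$. If $\Delta(\sigma)\ne\emptyset$, its fixed curve $y^2=f$ is a double cover of $\mathbb P^1$ branched along $\Delta(\sigma)$, of genus $|\Delta(\sigma)|/2-1$.
* **(F3)** A finite subgroup on which $\Delta$ is non-trivial is $\mathbb Z/2$, or $(\mathbb Z/2)^2$, or dihedral of order $2n\geq6$. Indeed, all other finite subgroups of $\mathrm{PGL}_2(K)$ are generated by elements of order at least 3. In the dihedral case, rotations have $\Delta=\emptyset$ and all reflections have the same $\Delta$.

**Proposition 4.1.** *Let $\rho,\rho'\colon G\to J$ be embeddings of a finite group with the same projection $\beta\colon G\to\mathrm{PGL}_2(\mathbb C)$. Put $N=\ker\beta$. Assume:*

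1. *$\Delta(\rho(h))=\Delta(\rho'(h))$ for all $h\in N$;*
2. *for some involution $\sigma\in N$ with $\Delta(\rho(\sigma))\neq\emptyset$, the double covers fixed by $\rho(\sigma)$ and $\rho'(\sigma)$ are isomorphic over $\mathbb P^1$, equivariantly for the centralizer $C$ of $\sigma$ in $G$.*

*Then $\rho(G)$ and $\rho'(G)$ are conjugate in $J$. If $|N|=2$, then $\rho$ and $\rho'$ are conjugate.*

*Proof.* The hypotheses are preserved when $\rho$ or $\rho'$ is conjugated by an element of $\mathrm{PGL}_2(K)$. Put
$$d(g)=\rho'(g)\rho(g)^{-1}\in\mathrm{PGL}_2(K).$$

Suppose we have arranged that $\rho(\sigma)=\rho'(\sigma)$ is $y\mapsto f/y$, with fixed curve $\Gamma$. The isomorphism in hypothesis 2 is then the identity or the covering involution $\iota$ of $\Gamma$. Both commute with every automorphism of $\Gamma$ that descends to $\mathbb P^1$. In this situation, therefore,
$$d(g)\text{ commutes with }\rho(\sigma)\text{ and fixes }\Gamma,\quad\text{for all }g\in C.\tag{4.1}$$
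We treat the three cases of (F3).

**Case $N=\mathbb Z/2$.** This is Blanc's argument, applied to an arbitrary finite group. Here $C=G$, and by (F2) we may assume (4.1).

The group $\bar G=G/N$ acts faithfully on $K$ and on $L=\mathbb C(\Gamma)=K(\sqrt f)$. The elements of $\mathrm{PGL}_2(K)$ that fix $\Gamma$ form the abelian group
$$T=\Big\{y\mapsto\frac{ay+bf}{by+a}\Big\}\cong L^*/K^*,$$
where the displayed map corresponds to $z=a+b\sqrt f$.

The derivative of this map at $y=\sqrt f$ is $\iota(z)/z$. This derivative is independent of the fibre coordinate and determines the map. Hence conjugation by $\rho(G)$ on $T$ is the natural action of $\bar G$ on $L^*/K^*$.

By (4.1), and since $d(\sigma)=1$, the map $d$ is a cocycle of $\bar G$ with values in $T$. Consider the exact sequence
$$H^1(\bar G,L^*)\to H^1(\bar G,L^*/K^*)\to H^2(\bar G,K^*).$$
The left group vanishes by Hilbert's Theorem 90. The right group embeds in $\operatorname{Br}(K^{\bar G})$, which vanishes by Tsen's theorem. So $d$ is a coboundary, which means that $\rho$ and $\rho'$ are conjugate by an element of $T$.

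**Case $N=(\mathbb Z/2)^2$.** Lift the images under $\rho$ of two generators of $N$ to matrices $M_1,M_2$. These have trace zero and anticommute, and $M_i^2=f_i\in K^*$. By hypothesis 1, the corresponding lifts for $\rho'$ can be scaled to have the same squares.

Each pair of lifts defines an isomorphism from the quaternion algebra $(f_1,f_2)$ to the algebra of $2\times2$ matrices over $K$. By the Skolem–Noether theorem, we may assume that $\rho=\rho'$ on $N$.

Then every $d(g)$ centralizes $\rho(N)$. A Klein four-group in $\mathrm{PGL}_2$ is its own centralizer. So $d(g)\in\rho(N)$ and $\rho'(G)=\rho(G)$.

**Case $N$ dihedral of order $2n\geq6$.** Diagonalize the rotations by (F1), and then rescale $y$. By hypothesis 1, we may assume that $\rho(\sigma)=\rho'(\sigma)$ is $y\mapsto f/y$, and that $\rho(N)$ and $\rho'(N)$ both equal
$$D=\{y\mapsto cy,\ \ y\mapsto cf/y\ :\ c^n=1\}.$$
The normalizer $\tilde D$ of $D$ in $\mathrm{PGL}_2(K)$ is given by the same formulas with $c^{2n}=1$. It contains every $d(g)$.

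Suppose $n$ is even. The elements of $\tilde D\setminus D$ exchange the two conjugacy classes of reflections of $D$. Each of $\rho(g)$ and $\rho'(g)$ exchanges these classes exactly when $g$ exchanges the two classes in $N$. So $d(g)$ preserves them, and $d(g)\in D$.

Suppose $n$ is odd. All reflections are conjugate in $N$, so $G=NC$. For $g\in C$, property (4.1) shows that $d(g)$ is one of $y\mapsto\pm y$ and $y\mapsto\pm f/y$, and that the sign is $+$. So $d(g)\in D$.

In both cases $\rho'(G)=\rho(G)$. ∎

## 5. Proof of Theorem B

Let $X,Y$ be stably equivalent $G$-surfaces, each a del Pezzo surface or a $G$-invariant conic bundle. Assume that the action on $X$ is not exceptional. Passing to a power of the given element, we have an element $\sigma$ of prime order $p$ with $\gamma(\sigma)\ge2$. Fix maps $\theta_H$ and $\varphi_\sigma$ as in Theorem 2.2.

### 5.1. Del Pezzo surfaces

The following description is classical.

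**Lemma 5.1.** *If $X$ is a del Pezzo surface, then $(X,\sigma)$ is one of the following, where $\omega$ is a primitive cube root of unity.*

| $X$ | $\sigma$ | $\Gamma_\sigma$ |
|---|---|---|
| $w^2=q_4(x,y,z)$ | $w\mapsto -w$ | non-hyperelliptic, genus 3 |
| $w^2=z^3+f_4(x,y)z+f_6(x,y)$ | $w\mapsto-w$ | non-hyperelliptic, genus 4 |
| $w^2=z^3+f_6(x,y)$ | $z\mapsto\omega z$ | genus 2 |

*The element $\sigma$ is central in $\operatorname{Aut}X$ and generates the kernel of $\operatorname{Aut}X\to\operatorname{Aut}\Gamma_\sigma$. For two surfaces in the same row, every isomorphism of the curves extends to an isomorphism of the surfaces.*

*Proof.* We have $h^0(K_X+\Gamma_\sigma)=\gamma(\sigma)\geq2$, so $\Gamma_\sigma$ is not contained in an anticanonical divisor. An automorphism that fixes $\Gamma_\sigma$ therefore acts trivially on the target of the anticanonical map.

This forces $K_X^2\le2$. If $K_X^2=2$, such an automorphism is trivial or is the Geiser involution. If $K_X^2=1$, it is an automorphism of the generic elliptic curve of the pencil $|-K_X|$. The Weierstrass equation then gives the last two rows. The centrality of $\sigma$ and the kernel can be read off from these descriptions.

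The line bundle $-K_X|_{\Gamma_\sigma}$ is intrinsic to the curve. It is the canonical bundle in rows 1 and 3, and the unique $g^1_3$ in row 2. Its section ring is a graded hypersurface ring, with respective equations
$$q_4,\qquad z^3+f_4z+f_6,\qquad w^2-f_6.$$
So an isomorphism of the curves comes from a graded change of variables that carries one equation to a multiple of the other. The surface is obtained by adjoining a $p$-th root of this equation, so the isomorphism extends. ∎

On a conic bundle, a fixed curve of positive genus dominates the base. By (F1) and (F2), $p=2$ and $\Gamma_\sigma$ is hyperelliptic in that case. Since $\Gamma_\sigma\cong\Gamma'_\sigma$, either $X$ and $Y$ are both conic bundles, or both lie in the same row of Lemma 5.1.

In the second case, $\varphi_\sigma$ is $G$-equivariant and extends to an isomorphism $\Psi\colon X\to Y$. The subgroups $\Psi G\Psi^{-1}$ and $G$ of $\operatorname{Aut}Y$ both contain the kernel of $\operatorname{Aut}Y\to\operatorname{Aut}\Gamma'_\sigma$, and they have the same image. They are therefore equal, which proves Theorem B in this case.

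### 5.2. Conic bundles: transferring branch points

Now let $\pi\colon X\to\mathbb P^1$ and $\pi'\colon Y\to\mathbb P^1$ be conic bundles, and let $\beta,\beta'$ be the actions of $G$ on the bases. By Tsen's theorem, both actions define embeddings of $G$ in $J$.

Every element that fixes a curve of positive genus lies in $\ker\beta$. Conversely, $\ker\beta$ is generated by the involutions with $\gamma>0$. This is clear in the first and third cases of (F3). In the Klein case, one branch set has at least 6 points and is the symmetric difference of the other two, so one of those has at least 4 points. The same applies to $\beta'$. Theorem 2.2 thus gives
$$\ker\beta=\ker\beta'=:N.$$

For $h\in N$, write $\Delta_h$ and $\Delta'_h$ for the sets of Section 4. Put $\Delta=\bigcup_h\Delta_h$ and $\Delta'=\bigcup_h\Delta'_h$.

Let $\Sigma$ be the set of involutions $\sigma\in N$ with $\gamma(\sigma)\ge2$. For $\sigma\in\Sigma$ the hyperelliptic pencil is unique, so $\varphi_\sigma$ descends to a Möbius transformation $m_\sigma$. It satisfies
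$$m_\sigma(\Delta_\sigma)=\Delta'_\sigma,\qquad m_{g\sigma g^{-1}}\,\beta(g)=\beta'(g)\,m_\sigma\quad(g\in G).\tag{5.1}$$

To apply Proposition 4.1 we need a single Möbius transformation that matches all the branch sets. We obtain it from the cohomology of the whole group $N$. Below, a *pair* is a set of two points.

**Lemma 5.2.** *Let $S\subset\Delta$ be a pair whose two points belong to exactly the same sets $\Delta_h$. Then there is a subset $S'\subset\Delta'$ such that, for every involution $\sigma\in N$:*

* *(a) if $S\cap\Delta_\sigma=\emptyset$, then $S'\cap\Delta'_\sigma$ is $\emptyset$ or $\Delta'_\sigma$;*
* *(b) if $S\subset\Delta_\sigma$ and $\sigma\in\Sigma$, then $m_\sigma S$ is $S'\cap\Delta'_\sigma$ or its complement in $\Delta'_\sigma$.*

*Proof.* We first recall that an involution $\sigma\in N$ exchanges two components of the fibre over $b$ exactly when $b\in\Delta_\sigma$.

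Suppose $b\in\Delta_\sigma$, and let $P_b$ be the ramification point of the fixed double cover above $b$. In suitable local coordinates at $P_b$, the involution is $(s,t)\mapsto(s,-t)$. The function $\pi$ is invariant and its restriction to $t=0$ is ramified, so $P_b$ is a critical point of $\pi$. Thus $P_b$ is the node of a singular fibre, with tangent cone $\alpha s^2+\alpha' t^2$ and $\alpha\alpha'\neq0$. The two components are exchanged, and each meets the fixed curve transversally.

Conversely, if the components are exchanged, the node is the only fixed point of the fibre. So $b$ is a branch point of the fixed double cover.

Since $N$ is generated by involutions, it acts on the components of a singular fibre over $b$ by the character $\chi_b$ with
$$\chi_b(h)=-1\iff b\in\Delta_h.$$

Let $V\subset\operatorname{Pic}X$ be the kernel of the degree on a general fibre. It has a basis consisting of the fibre class $F$ and one component $F_b$ of each singular fibre. Since $H^1(N,\mathbb Z)=0$, every class in $H^1(N,\operatorname{Pic}X)$ is represented by a cocycle $c$ with values in $V$.

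The coefficient of $F_b$ in $c$ is a cocycle with values in $\mathbb Z(\chi_b)$. It vanishes on $\ker\chi_b$, and for $b\in\Delta$ it takes a constant value $s_b$ outside $\ker\chi_b$. Put
$$S(c)=\{b\in\Delta: s_b\text{ is odd}\}.$$
For an involution $\sigma\in N$, the relation $c(\sigma)+\sigma c(\sigma)=0$ gives
$$c(\sigma)=\sum_{b\in\Delta_\sigma}s_bF_b-\tfrac12\Big(\sum_{b\in\Delta_\sigma}s_b\Big)F.$$
In particular, $|S(c)\cap\Delta_\sigma|$ is even.

When $\gamma(\sigma)>0$, identify $\operatorname{Pic}(\Gamma_\sigma)[2]$ as usual with the group of even subsets of $\Delta_\sigma$ modulo complements. A subset $B$ corresponds to $\sum_{b\in B}P_b-\frac{|B|}2F|_{\Gamma_\sigma}$. The formula above then says that
$$r_\sigma[c]\text{ is the class of }S(c)\cap\Delta_\sigma.\tag{5.2}$$
All of this also holds on $Y$.

Now let $S=\{b_1,b_2\}$ be as in the statement, so that $\chi_{b_1}=\chi_{b_2}=:\chi$. Define $c$ to be $0$ on $\ker\chi$ and $F_{b_1}-F_{b_2}$ elsewhere. This is a cocycle with $S(c)=S$. Represent $\theta_N^{-1}[c]$ by a cocycle $c'$ with values in $V'$, and put $S'=S(c')$.

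If $\gamma(\sigma)>0$, then (a) and (b) follow from (5.2) and Theorem 2.2, since $\varphi_\sigma^*$ is bijective on 2-torsion. If $\gamma(\sigma)=0$, then (a) holds because $|\Delta'_\sigma|\le2$ and $|S'\cap\Delta'_\sigma|$ is even. ∎

### 5.3. Conic bundles: matching the bases

**Lemma 5.3.** *All the maps $m_\sigma$ with $\sigma\in\Sigma$ are equal. Their common value $m$ satisfies $m(\Delta_h)=\Delta'_h$ for every $h\in N$.*

*Proof.* We use the following remark. If two Möbius transformations give the same image for each of the three pairs in a three-point set, then they agree on these points and so are equal.

If $|N|=2$, there is nothing to prove.

Suppose $N$ is dihedral of order at least 6. Then $\Sigma$ is the set of reflections. All of them have the branch sets $\Delta$ and $\Delta'$, with $|\Delta'|\geq6$. Let $\sigma,\tau\in\Sigma$ and let $S\subset\Delta$ be a pair. By Lemma 5.2(b), the pairs $m_\sigma S$ and $m_\tau S$ are equal or complementary in $\Delta'$. They are too small to be complementary. So $m_\sigma=m_\tau$, and the lemma follows from (5.1).

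It remains to treat $N=\{1,\sigma_1,\sigma_2,\sigma_3\}$. Write $\Delta_i$ and $m_i$ for $\Delta_{\sigma_i}$ and $m_{\sigma_i}$, and put $A_i=\Delta\setminus\Delta_i$. Then
$$\Delta=A_1\sqcup A_2\sqcup A_3,\qquad\Delta_i=A_j\sqcup A_k\quad\text{for }\{i,j,k\}=\{1,2,3\}.$$
The numbers $a_i=|A_i|$ have the same parity. Number the involutions so that $a_1\le a_2\le a_3$. Then $\sigma_1\in\Sigma$, so $a_2+a_3\geq6$ and $a_3\ge3$. Define $A'_i$ and $a_i'$ in the same way on $Y$.

Apply Lemma 5.2 to a pair $S\subset A_3$. By (a), after replacing $S'$ by $\Delta'\setminus S'$ if necessary, we have $S'\subset A'_3$. Then (b) gives
$$m_iS\in\{S',\ \Delta'_i\setminus S'\}\qquad\text{for each }i\in\{1,2\}\text{ with }\sigma_i\in\Sigma.\tag{5.3}$$

**Case 1: $\sigma_2\in\Sigma$.** By (5.3), the set $m_1S\mathbin\triangle m_2S$ is one of $\emptyset,\Delta'_1,\Delta'_2,\Delta'_3$. It has at most 4 points, so it is $\emptyset$ or $\Delta'_3$. Call $S$ *bad* if this set is non-empty. If no pair is bad, then $m_1=m_2$, because $a_3\geq3$.

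Suppose a bad pair exists. Then $\Delta'_3=A'_1\sqcup A'_2$ is non-empty. For any bad pair $S$, the set $m_2S\subset\Delta'_2$ is disjoint from $A'_2$, so $A'_2\subset m_1S$. Similarly $A'_1\subset m_2S$. Thus every bad pair contains the non-empty set
$$B=m_1^{-1}A'_2\cup m_2^{-1}A'_1.$$

The three pairs in a three-point set have empty symmetric difference, so an even number of them are bad. Hence there are at least two bad pairs, and $|B|=1$.

It follows that $|\Delta'_3|\le2$, so $\gamma(\sigma_3)=0$. This gives $a_1+a_2\le2$, and therefore $a_3\ge4$. The set $A_3\setminus B$ has at least three points and contains no bad pair. So again $m_1=m_2$.

If also $\sigma_3\in\Sigma$, then $a_1+a_2\ge6$, so $a_2\ge3$. The same argument with the indices 2 and 3 exchanged gives $m_1=m_3$.

Finally, $m=m_1=m_2$ carries $\Delta_1$ to $\Delta'_1$ and $\Delta_2$ to $\Delta'_2$. It therefore carries $\Delta_3=\Delta_1\mathbin\triangle\Delta_2$ to $\Delta'_3$.

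**Case 2: $\sigma_2\notin\Sigma$.** Then $\Sigma=\{\sigma_1\}$ and $a_1+a_3=4$. So $(a_1,a_2,a_3)$ is $(1,3,3)$, $(0,2,4)$ or $(0,4,4)$. The first triple gives genera $2,1,1$; this is the exceptional case, which we excluded. Hence $a_1=0$ and $a_3=4$.

Equality of the genera on $X$ and $Y$ gives $|\Delta'_1|=|\Delta_1|$, $|\Delta'_2|=|\Delta_2|$ and $|\Delta'_3|\le|\Delta_3|$. Therefore
$$2a'_1=|\Delta'_2|+|\Delta'_3|-|\Delta'_1|\le2a_1=0,$$
and so $a'_i=a_i$ for all $i$.

By (5.3), each pair $S\subset A_3$ satisfies $m_1S\subset A'_3$ or $m_1S\supset A'_2$. Since $a'_2\ge2$, the second alternative holds for at most one pair. Every point of $A_3$ thus lies in a pair of the first kind. So $m_1A_3=A'_3$, and then $m_1A_2=A'_2$ by (5.1). This proves the lemma. ∎

**End of the proof of Theorem B.** Replace $\pi'$ by $m^{-1}\circ\pi'$. By (5.1) and Lemma 5.3, we now have $\beta=\beta'$ and $\Delta_h=\Delta'_h$ for all $h\in N$.

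For $\sigma\in\Sigma$, the map $\varphi_\sigma$ is an isomorphism over $\mathbb P^1$. It is equivariant for the centralizer of $\sigma$ by Theorem 2.2. Proposition 4.1 shows that the two subgroups are conjugate in $J\subset\mathrm{Cr}_2$. ∎

## 6. Proof of Theorem C

Let $G,G'$ be stably conjugate cyclic subgroups of order at least 7. By Theorem 2.2, corresponding elements of prime order have the same value of $\gamma$.

If all these values are $0$, then $G$ and $G'$ are conjugate by [Bl, Theorem 1]. If one of them is at least 2, then Theorem B applies, because a cyclic group is not exceptional. So assume that the largest value is $1$. We list the conjugacy classes with this property.

**Groups preserving a conic bundle.** By (F3), the kernel $N$ of the action on the base has order 2. The cyclic group $G/N$ has order at least 4, acts faithfully on $\mathbb P^1$, and preserves the four branch points. So it has order 4, and $|G|=8$.

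We may take the fixed curve to be $y^2=x^4-1$, with a generator acting by $(x,y)\mapsto(ix,\pm y)$. The two resulting groups of automorphisms of the curve are conjugate under $(x,y)\mapsto(1/x,\,iy/x^2)$. By Proposition 4.1, there is only one conjugacy class.

**Other groups.** By [Bl, Theorem 3 and Table 1], these belong to Blanc's families #18–#29. The groups in #18, #20 and #23 contain a Bertini involution, which fixes a curve of genus 4, so they do not occur here.

Each remaining family is a single conjugacy class, and none has order 8. The only two with the same order are #21 and #22, of order 12:

| Family | Surface | Generator, acting on $(w,x,y,z)$ |
|---|---|---|
| #21 | $w^3+x^3+yz^2+y^2x=0$ | $\mathrm{diag}(\omega,1,-1,i)$ |
| #22 | $w^2=x^3y+y^4+z^4$ | $\mathrm{diag}(1,\omega,1,i)$ |

In both, the involution fixes the elliptic curve $z=0$. The subgroup of order 4 acts trivially on this curve in #22 and non-trivially in #21. So there is no non-constant equivariant map from the curve in #22 to the curve in #21. By Theorem 2.2, these two groups are not stably conjugate.

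Thus no two distinct classes in the list are stably conjugate, and $G$ is conjugate to $G'$. ∎
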